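# On normal transport in the infinite dimensional Hubbard dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the transport of charge and energy in the Hubbard model on $\mathbb Z^d$, with hopping $(2d)^{-1/2}$, at infinite temperature and arbitrary density. The current correlations are shown to converge as $d\to\infty$. For every interaction $U\neq0$ their limits have absolutely continuous spectrum, so the Drude weights tend to zero with the dimension. For $0<|U|\le U_0$, where $U_0$ is an absolute constant, the limiting Green–Kubo integrals converge absolutely and form a positive definite matrix, and charge spreads diffusively. The model has no disorder, noise or reservoirs, and $U$ is not scaled to zero. The analysis starts from iterated brackets of fermionic observables, which resemble the correlation errors of Paul, Pulvirenti and Simonella.

**Contents.** 1. Introduction. 2. Model and main result. 3. Proof of Theorem 2.2. 4. Return to the transport problem. Appendix. Decoupling of the layers.

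## 1. Introduction

The laws of Ohm and Fourier rest on the decay of currents. In a crystal of free electrons a current, once created, flows forever. Interactions are expected to destroy it so quickly that the time integral of the equilibrium current correlation converges. This Green–Kubo integral is then the conductivity, and the conserved quantities spread diffusively. Proving this for an interacting, translation invariant Hamiltonian, with no randomness in the dynamics, is a long-standing problem [BLR].

We address it for the Hubbard model in the limit of large coordination number $N=2d$, introduced by Metzner and Vollhardt [MV]. In this limit the kinetic and interaction energies stay comparable, and the dynamics keeps a nontrivial memory. The physical theory [GKKR, Pe] makes three predictions.

* *Absence of vertex corrections.* The current correlations are quadratic expressions in the one-particle spectral functions [Kh].
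* *Absence of ballistic transport.* For $U\ne0$, no part of the currents survives at long times.
* *Normal conductivity.* The Green–Kubo integrals are finite and positive.

The following picture explains them. The bonds in one lattice direction couple the hyperplanes orthogonal to it only weakly. The current correlation should therefore be the probability that a particle and a hole, placed in adjacent hyperplanes, have not yet produced further excitations. Each site sees its $N$ neighbours as a free Fermi bath. The interaction emits particle–hole pairs into this bath, at a rate of order $U^2$ when $U$ is small. The conductivity should then be of order $U^{-2}$.

At infinite temperature, we prove the first prediction for all $U$, the second for all $U\neq0$, and the third for all sufficiently small $U\ne0$.

Our first estimates resemble those of Paul, Pulvirenti and Simonella [PPS]. For a mean field system they replace the marginals $F_j$ by the correlation errors
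$$E_j=\prod_{i\le j}(1-P_i)F_j,$$
where $P_i$ substitutes the mean field state for particle $i$. The errors solve a hierarchy with small sources, which gives $\|E_j\|\le(Cj/\sqrt N)^j$. For a fermionic observable, the counterpart of $1-P_i$ is the graded bracket with a mode. We take as modes the bath fields of a site at different times. The resulting errors again solve a closed hierarchy and obey the same bound. This shows that the bath is Gaussian, with an error that can be summed over the whole lattice.

As in [PPS], these estimates hold on bounded time intervals. Two further arguments reach infinite times. The first shows that purely elastic scattering, on a set of energies of positive measure, is incompatible with the cubic equation of motion. The second bounds the rate of pair production from below at every energy.

Section 2 contains the model, the results and the correlation equations. The proof occupies Section 3, apart from a computation deferred to the Appendix. Section 4 discusses earlier work.

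The limit $d\to\infty$ is always taken before $t\to\infty$. We do not prove normal transport in any fixed dimension. Finite temperatures, and the finiteness of the conductivity at large $U$, also remain open.

## 2. Model and main result

### 2.1. The model

**2.1.1. State of the system.** Consider the CAR algebra generated by $a_{x\sigma}$, $x\in\mathbb Z^d$, $\sigma\in\{\uparrow,\downarrow\}$, and put $n_{x\sigma}=a^*_{x\sigma}a_{x\sigma}$. The symbol $\psi_x$ stands for any of the four operators $a_{x\sigma},a^*_{x\sigma}$. The graded bracket $[X,Y\}$ is the anticommutator if $X$ and $Y$ are both odd, and the commutator otherwise. We write $|x|$ for the $\ell^1$ norm.

Fix $\rho\in(0,1)$ and set $\chi=\rho(1-\rho)$. Let $\langle\cdot\rangle$ be the infinite temperature Gibbs state, in which the modes are occupied independently with probability $\rho$. Let $L^2$ be the completion of the algebra for
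$$(X,Y)=\rho^{-1}\langle X^*Y\rangle,\qquad \|X\|_2^2=(X,X).$$
Two standard facts hold for this state over any one-particle space.

(a) Say that $X$ has charge $k$ if it lowers the particle number by $k$. Then
$$\langle XY\rangle=\Big(\frac{1-\rho}{\rho}\Big)^k\langle YX\rangle. \tag{1}$$
Consequently right multiplication by $X$ is bounded on $L^2$, and the vector $1$ is separating for the von Neumann algebra. For $k=\pm1$,
$$\langle XY\rangle=c_X\langle\{X,Y\}\rangle, \tag{2}$$
with $c_X=1-\rho$ and $c_X=\rho$ respectively.

(b) Given an orthonormal basis of modes, a Wick monomial is an ordered product with one factor $1$, $a$, $a^*$ or $a^*a-\rho$ for each mode. These monomials form an orthogonal basis of $L^2$. Each $a$ contributes a factor $\rho$ to $\langle X^*X\rangle$, and each $a^*$ a factor $1-\rho$. Up to a sign, the bracket with $a$ deletes $a^*$, and it kills the monomials without $a^*$. The same holds with $a$ and $a^*$ exchanged. In particular,
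$$\|X-\langle X\rangle\|_2^2\le\sum_{x}\sum_{\psi_x}\|[\psi_x,X\}\|_2^2. \tag{3}$$
We denote by $\mathcal N$ the operator that multiplies a Wick monomial by its degree, and by $\Pi_1$ the projection on degree one.

**2.1.2. Evolution equations.** Put $N=2d$ and $\epsilon=N^{-1/2}$. Let $\mathsf A$ be the adjacency matrix of $\mathbb Z^d$ and $h=-\epsilon\mathsf A$. The Hamiltonian is
$$H=\sum_{x,y,\sigma}h_{xy}a^*_{x\sigma}a_{y\sigma}+U\sum_x(n_{x\uparrow}-\rho)(n_{x\downarrow}-\rho).$$
Subtracting $\rho$ only shifts the chemical potential. The Heisenberg dynamics $X(t)=\tau_t(X)$ preserves the state, and
$$i\dot a_{x\sigma}=\sum_yh_{xy}a_{y\sigma}+f_{x\sigma},\qquad f_{x\sigma}=U(n_{x,-\sigma}-\rho)a_{x\sigma}. \tag{4}$$
The Green function is $G_x(t)=(a_{x\uparrow},a_{0\uparrow}(t))$.

**2.1.3. Currents.** On the torus of side $L$, write $H=\sum_l(H_l+\epsilon W_l)$. Here $H_l$ collects the terms inside the layer $x_1=l$, and
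$$W_l=-\sum_{x_1=l,\ \sigma}\big(a^*_{x+e_1,\sigma}a_{x\sigma}+\text{h.c.}\big).$$
Let $Q_l$ be the number of particles in the layer. The total currents of charge and energy in the direction $e_1$ are
$$\mathcal J^0=\frac{i\epsilon}2\sum_l[Q_l-Q_{l+1},W_l],$$
$$\mathcal J^1=\frac{i\epsilon}2\sum_l[H_l-H_{l+1},W_l]+i\epsilon^2\sum_l[W_l,W_{l+1}].$$
They are the formal time derivatives of $\sum lQ_l$ and of $\sum\big(lH_l+(l+\frac12)\epsilon W_l\big)$. For $\alpha,\beta\in\{0,1\}$, the current correlations and the Drude weights are
$$\mathcal C_d^{\alpha\beta}(t)=\lim_{L\to\infty}\frac{\langle\mathcal J^\alpha(t)\mathcal J^\beta\rangle}{4\chi\epsilon^2L^d},\qquad \mathcal D_d^{\alpha\beta}=\lim_{T\to\infty}\frac1T\int_0^T\mathcal C_d^{\alpha\beta}(t)\,dt.$$
The normalization gives $\mathcal C_d^{00}(0)=1$. At fixed $d$ and $t$, the infinite volume limits and the lattice sums used below converge by the Lieb–Robinson bound [BP].

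**2.1.4. Correlation error.** Remove from $H$ all terms that involve the origin. Denote the resulting cavity dynamics by $X^\circ(t)$, and set
$$\eta_\sigma(t)=\sum_yh_{0y}\,a^\circ_{y\sigma}(t).$$
Fix $T>0$. A *bath field* is an operator $\eta_\sigma(s)$ or $\eta_\sigma(s)^*$ with $s\in[0,T]$. It has norm one.

**Definition 2.1.** Let $B_1,\dots,B_j$ be bath fields and $\partial_i=[B_i,\cdot\}$. For $J=\{i_1<\dots<i_k\}\subset\{1,\dots,j\}$ and $x\ne0$, the correlation error is
$$E_J(\psi_x,t)=\partial_{i_1}\cdots\partial_{i_k}\psi^\circ_x(t).$$
We put $e_J(x,t)=\max_{\psi_x}\|E_J(\psi_x,t)\|$ and $e_J(0,t)=0$.

### 2.2. Main result

Let $\gamma(\xi)=(2\pi)^{-1/2}e^{-\xi^2/2}$.

**Theorem 2.2.** *Let $\rho\in(0,1)$ and $U\in\mathbb R$. There are probability measures $\mu_\xi$ on $\mathbb R$, indexed by $\xi\in\mathbb R$, with the following properties.*

*(i) As $d\to\infty$, locally uniformly in $t\geq0$, $\mathcal C_d^{\alpha\beta}(t)$ converges to*
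$$\mathcal C^{\alpha\beta}(t)=\int d\xi\,\gamma(\xi)\iint\Big(\frac{\omega+\omega'}2\Big)^{\alpha+\beta}\cos\big((\omega-\omega')t\big)\,\mu_\xi(d\omega)\mu_\xi(d\omega'). \tag{5}$$
*For $\alpha=\beta=0$ the error is $O(d^{-1/2})$.*

*(ii) If $U\ne0$, then $\mu_\xi$ is absolutely continuous for almost every $\xi$. In particular $\mathcal C^{\alpha\beta}(t)\to0$ as $t\to\infty$.*

*(iii) There is an absolute constant $U_0>0$ such that, for $0<|U|\le U_0$, the integrals*
$$\kappa^{\alpha\beta}=\int_0^\infty\mathcal C^{\alpha\beta}(t)\,dt$$
*converge absolutely and form a positive definite matrix $\kappa$. Moreover,*
$$\lim_{U\to0}\chi U^2\kappa=\frac3{2\sqrt\pi}\begin{pmatrix}1&0\\0&3/2\end{pmatrix}. \tag{6}$$

Let $\tilde n_x=n_{x\uparrow}+n_{x\downarrow}-2\rho$. The mean square displacement of charge is
$$M_d(t)=\frac1{2\chi}\sum_x(x\cdot x)\,\langle\tilde n_x(t)\tilde n_0\rangle.$$

**Corollary 2.3.** *For every $U\ne0$, $\lim_{d\to\infty}\mathcal D_d^{\alpha\beta}=0$. For $0<|U|\le U_0$,*
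$$\lim_{t\to\infty}\lim_{d\to\infty}\frac{M_d(t)}t=2\kappa^{00}\in(0,\infty).$$

*Proof.* The function $\mathcal C_d^{\alpha\alpha}$ is the Fourier transform of a positive even measure, whose atom at zero is $\mathcal D_d^{\alpha\alpha}$. Since the Fejér kernel is positive,
$$0\le\mathcal D_d^{\alpha\alpha}\le\frac2T\int_0^T\Big(1-\frac tT\Big)\mathcal C_d^{\alpha\alpha}(t)\,dt.$$
Let $d\to\infty$ and then $T\to\infty$. The off-diagonal weights follow by Cauchy–Schwarz.

The continuity equation and two summations by parts give $M_d''=4d\epsilon^2\mathcal C_d^{00}=2\mathcal C_d^{00}$, with $M_d(0)=M_d'(0)=0$. Hence $M_d(t)\to2\int_0^t(t-s)\mathcal C^{00}(s)\,ds$, and (iii) applies. ∎

**Remark 2.4.** For $U=0$ one has $\mu_\xi=\delta_\xi$, $\mathcal D_d^{00}=1$ and $M_d(t)=t^2$. The decay is therefore entirely due to the interaction. Positive definiteness in (iii) also means that the thermal coefficient at zero electric current, $\kappa^{11}-(\kappa^{01})^2/\kappa^{00}$, is finite and nonzero.

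### 2.3. The correlation equations

Each $\partial_i$ is a graded derivation. Applying these derivations to the cavity version of (4) gives
$$\begin{aligned}i\partial_tE_J(a_{x\uparrow})={}&\sum_{y\ne0}h_{xy}E_J(a_{y\uparrow})-U\rho E_J(a_{x\uparrow})\\&+U\sum_{J=J_1\sqcup J_2\sqcup J_3}\pm E_{J_1}(a^*_{x\downarrow})E_{J_2}(a_{x\downarrow})E_{J_3}(a_{x\uparrow}),\end{aligned} \tag{7}$$
and similarly for the other three fields. The on-site terms that are linear in $E_J$ have total norm at most $4|U|e_J$. The remaining terms are bounded by
$$S_J=|U|\sum{}'\,e_{J_1}e_{J_2}e_{J_3},$$
where the prime requires at least two nonempty parts.

Let $s$ be the time of the innermost bath field in $E_J$. At $t=s$ the innermost bracket is a scalar, so
$$e_J(x,s)\le\epsilon\mathbf 1_{|x|=1}\quad(|J|=1),\qquad e_J(x,s)=0\quad(|J|\ge2). \tag{8}$$
The sources vanish at the origin. This is the reason why each additional index gains a factor $N^{-1/2}$.

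## 3. Proof of Theorem 2.2

In Sections 3.1–3.3 and in the Appendix, $C$ depends only on $T$, $U$ and $\rho$. We take $d$ so large that $q=(T+1)\epsilon\le1/4$, and put $\varphi(x)=(2q)^{|x|}$. Then
$$\sum_x\varphi(x)^2=\Big(\frac{1+4q^2}{1-4q^2}\Big)^d\le C. \tag{9}$$

### 3.1. Size of the errors

**Proposition 3.1.** *For $|J|=j\ge1$ and $t\in[0,T]$,*
$$e_J(x,t)\le C^jj!\,\epsilon^{j-1}\varphi(x).$$
*In particular $e_J(x,t)\le(Cj/\sqrt N)^j$ for $|x|=1$.*

*Proof.* The kernel of $e^{s\epsilon\mathsf A}$ factorizes over the coordinates:
$$(e^{s\epsilon\mathsf A})_{x0}=\prod_{i=1}^d\sum_{k\ge0}\frac{(s\epsilon)^{2k+|x_i|}}{k!\,(k+|x_i|)!}\le e^{s^2/2}(s\epsilon)^{|x|}.$$
Apply Gronwall's lemma to (7), forward and backward from the time in (8). For $j=1$ we obtain
$$e_J(x,t)\le C(e^{T\epsilon\mathsf A}\epsilon\mathsf A)_{x0}\le C(e^{(T+1)\epsilon\mathsf A})_{x0}\le C\varphi(x).$$
For $j\ge2$ we obtain
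$$e_J(x,t)\le C\sum_{y\ne0}q^{|x-y|}\sup_{t'\le T}S_J(y,t').$$

For $k\in\mathbb Z$ one has $\sum_{l\in\mathbb Z}q^{|k-l|+|l|}\le(2q)^{|k|}(1+3q^2)$. Also $\varphi(y)^2\le4q\cdot q^{|y|}$ when $y\ne0$. Therefore
$$\sum_{y\ne0}q^{|x-y|}\varphi(y)^2\le4q(1+3q^2)^d\varphi(x)\le C\epsilon\varphi(x).$$
Since $\varphi(y)\le C\epsilon$ for $y\ne0$, induction gives $e_J\le c_j\epsilon^{j-1}\varphi$, where $c_0=1$ and
$$\frac{c_j}{j!}\le C\sum_{j_1+j_2+j_3=j}{}'\ \frac{c_{j_1}c_{j_2}c_{j_3}}{j_1!\,j_2!\,j_3!}.$$
The numbers $c_j/j!$ are majorized by the Taylor coefficients of the solution of $F=Cs+C(3F^2+F^3)$, $F(0)=0$. This solution is analytic near zero, so $c_j\le C^jj!$. ∎

The orders $j\le2$ already control all the moments of the bath. Let $\operatorname{Wick}(\cdot)$ denote the signed sum over pairings, formed with the true two-point expectations.

**Lemma 3.2.** *For bath fields $B_1,\dots,B_k$ and $x\ne0$,*
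$$|\langle B_1\cdots B_k\rangle-\operatorname{Wick}(B_1,\dots,B_k)|\le C^kk^{k/2}\epsilon,$$
$$|\langle a^*_{x\uparrow}B_1\cdots B_k\rangle-\operatorname{Wick}(a^*_{x\uparrow},B_1,\dots,B_k)|\le C^kk^{k/2}\epsilon\varphi(x).$$

*Proof.* The Jacobi identity gives $[\{B_1,B_2\},\psi_y]=(\partial_1\partial_2+\partial_2\partial_1)\psi_y$, which vanishes for $y=0$. By Proposition 3.1, (3) and (9),
$$\|\{B_1,B_2\}-\langle\{B_1,B_2\}\rangle\|_2\le C\epsilon. \tag{10}$$

Let $\Gamma$ be even, with $\|\Gamma\|\le M$ and $\|[B,\Gamma]\|\le M\epsilon$ for every bath field $B$. For even $k$, (2) and the Leibniz rule give
$$\langle B_1\cdots B_k\Gamma\rangle=c_{B_1}\sum_{l=2}^k(-1)^l\langle B_2\cdots\{B_1,B_l\}\cdots B_k\Gamma\rangle+O(M\epsilon).$$
Replace each anticommutator by its mean. By (1), the difference can be moved cyclically to the right end, where (10) bounds its contribution by $C^kM\epsilon$. The worst error $w_k$ in
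$$\langle B_1\cdots B_k\Gamma\rangle\approx\operatorname{Wick}(B_1,\dots,B_k)\langle\Gamma\rangle$$
thus satisfies $w_0=0$ and $w_k\le(k-1)w_{k-2}+C^kM\epsilon$. Hence $w_k\le C^kk^{k/2}M\epsilon$. Odd moments vanish, so $\Gamma=1$ gives the first claim.

For the second claim, let $k$ be odd and $\Gamma_l=\{a^*_{x\uparrow},B_l\}$. By (2),
$$\langle a^*_{x\uparrow}B_1\cdots B_k\rangle=\rho\sum_l(-1)^{l-1}\langle B_1\cdots\Gamma_l\cdots B_k\rangle.$$
By Proposition 3.1, $\Gamma_l$ is admissible with $M=C\varphi(x)$. Commute it to the right and apply the bound on $w_{k-1}$. ∎

### 3.2. The impurity model

Let $D(t)=\int e^{-i\lambda t}\nu(d\lambda)$, where $\nu$ is a probability measure. Consider the CAR algebra generated by annihilation operators $a_\sigma$ and $\eta_\sigma[u]$. The latter are linear in $u\in L^2(\nu)$ and satisfy $\{\eta_\sigma[u],\eta_\sigma[u']^*\}=\int u\bar u'\,d\nu$. We equip this algebra with the state of density $\rho$.

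The free dynamics fixes $a_\sigma$ and maps $\eta_\sigma[u]$ to $\eta_\sigma[e^{-i\lambda t}u]$. Write $\eta_\sigma(t)=\eta_\sigma[e^{-i\lambda t}]$. The impurity dynamics $\tau_t$ is the perturbation of the free one by
$$V=U(n_\uparrow-\rho)(n_\downarrow-\rho)+\sum_\sigma\big(a_\sigma^*\eta_\sigma(0)+\text{h.c.}\big).$$
It preserves the state. As before, $a(t)$ and $f(t)$ evolve with $\tau_t$. An omitted spin is $\uparrow$.

We write $F*F'(t)=\int_0^tF(t-s)F'(s)\,ds$ and $\hat F(p)=\int_0^\infty e^{-pt}F(t)\,dt$. Define
$$R(t)=(a,a(t)),\qquad\Phi(t)=(f,f(t)).$$
Let $g$ and $K$ solve the Volterra equations
$$\dot g=-D*g,\quad g(0)=1,\qquad K=\Phi+\Phi*g*K. \tag{11}$$
Finally, let $c_\sigma(t)=g(t)a_\sigma-i\,g*\eta_\sigma(t)$.

**Lemma 3.3.** *With $\check u(s)=\int e^{i\lambda s}u\,d\nu$, one has*
$$\tau_t(\eta[e^{i\lambda t}u])=\eta[u]-i\int_0^t\check u(s)a(s)\,ds, \tag{12}$$
$$a(t)=c(t)-i\,g*f(t), \tag{13}$$
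$$i\,\Pi_1f(t)=K*\Pi_1a(t),\qquad(\eta(0),\tau_t\eta(0))=D(t)-D*R*D(t). \tag{14}$$
*The function $\hat K$ extends analytically to $\operatorname{Re}p>0$, where*
$$\hat R=\frac1{p+\hat D+\hat K}=\hat g(1-\hat\Phi\hat g), \tag{15}$$
$$\operatorname{Re}\hat K=\operatorname{Re}p\,\Big|\frac{\hat g}{\hat R}\Big|^2\|(1-\Pi_1)\hat f\|_2^2. \tag{16}$$

*Proof.* To obtain (12), differentiate its left side and use $[V,\eta[u]]=-\check u(0)a$. The choice $u=e^{-i\lambda t}$ gives $\tau_t\eta(0)=\eta(t)-iD*a(t)$. Hence
$$\dot a=-i\eta-D*a-if, \tag{17}$$
which proves (13). In particular $c(t)$ is the evolution of $a$ at $U=0$. Thus $\{c(t),c(s)^*\}=g(t-s)$, and $g$ is the Fourier transform of a probability measure $\nu_g$.

The left side of (12) is orthogonal to $a(t)$, by invariance of the state. This determines $(\eta[u],a(t))$. Since the particle number of each spin is conserved,
$$\Pi_1a(t)=R(t)a-i\,R*\eta(t). \tag{18}$$
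The second identity in (14) follows.

The vector $f$ has degree three, so (13) gives $(f,a(t))=-i\,g*\Phi(t)$ for all real $t$. Evaluating at $-t$ and conjugating gives $(a,f(t))=-i\,g*\Phi(t)$. Therefore $R=g-g*\Phi*g$. Together with (11), this proves (15) for large $\operatorname{Re}p$. Since $\operatorname{Re}\hat R>0$, (15) provides the analytic extension of $\hat K$.

Put $Y=a-i\hat\eta(p)$. Equations (17) and (18) read
$$(p+\hat D)\hat a=Y-i\hat f,\qquad\Pi_1\hat a=\hat RY.$$
Hence $i\Pi_1\hat f=\hat K\,\Pi_1\hat a$, which is the first identity in (14). The spectral theorem gives
$$\operatorname{Re}\hat R=\operatorname{Re}p\,\|\hat a\|_2^2,\qquad\operatorname{Re}p\,\|Y\|_2^2=\operatorname{Re}(p+\hat D).$$
Use Pythagoras' theorem and $(1-\Pi_1)\hat a=-i\hat g(1-\Pi_1)\hat f$. Dividing by $|\hat R|^2$ yields (16). ∎

For $\xi\in\mathbb R$, let $R_\xi$ solve
$$\dot R_\xi=-i\xi R_\xi-K*R_\xi,\qquad R_\xi(0)=1. \tag{19}$$
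By (16), $\hat R_\xi=(p+i\xi+\hat K)^{-1}$ has positive real part. Also $p\hat R_\xi\to1$ as $p\to+\infty$. Herglotz's theorem therefore gives a probability measure $\mu_\xi$ with
$$R_\xi(t)=\int e^{-i\omega t}\mu_\xi(d\omega).$$
Its second moment is $\xi^2+K(0)$.

All these objects depend on $D$. With ${}^\circ$ denoting the free evolution, the Dyson series is
$$\tau_tX=\sum_{k\ge0}i^k\int_{0\le s_1\le\dots\le s_k\le t}[V^\circ(s_1),\cdots[V^\circ(s_k),X^\circ(t)]\cdots]\,ds. \tag{20}$$
In $R$ and $\Phi$, the $k$-th integrand is a sum of at most $C^kk^{k/2}$ pairings. Each is a bounded coefficient times at most $k$ values of $D$, and $|D|\le1$. Write $\|D-D'\|_t=\sup_{[0,t]}|D-D'|$. It follows that $R(t)$ and $\Phi(t)$ are $C$-Lipschitz for $\|\cdot\|_t$ when $t\le T$. By (11), so are $g(t)$ and $K(t)$.

Duhamel's formula for (19) now gives, uniformly in $\xi$,
$$|R_\xi[D](t)-R_\xi[D'](t)|\le C\int_0^t\|D-D'\|_s\,ds,\qquad|\partial_\xi^kR_\xi(t)|\le C\quad(k\le3). \tag{21}$$

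### 3.3. Convergence of the correlations

Return to the lattice, and put $D_d(t)=(\eta_\uparrow(0),\eta_\uparrow(t))$. This function is continuous and positive definite, with $D_d(0)=1$. The impurity model built on $D_d$ has the same bath two-point functions as the lattice, by (1) and the spin symmetries.

For $x\ne0$, project $a_{x\uparrow}$ on the closed span of the $\eta_\uparrow(t)$. Let $a'_x$ be the corresponding bath mode of the impurity model, and put $a'_0=a$.

The series (20) also holds on the lattice, with the cavity dynamics as free dynamics. In each monomial, the expectation factorizes between the origin and the bath. Apply Lemma 3.2 term by term, using $\sum_kC^kk^{k/2}/k!<\infty$. For $X=a$ and $X=f$ at the origin, this gives
$$(a_{x\uparrow},X(t))=(a'_x,X(t))_{\rm imp}+O(\epsilon\varphi(x)). \tag{22}$$
Likewise, the two values of $(\eta(0),\tau_t\eta(0))$ differ by $O(\epsilon)$.

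Combining (4), translation invariance, (14) and (22), we find
$$\dot G_x=-i(hG)_x-K[D_d]*G_x+O(\epsilon\varphi(x)).$$
By (9), the error is $O(\epsilon)$ in $\ell^2$. Since $e^{-ith}$ is unitary, Gronwall's lemma gives
$$\|G(t)-R_h[D_d](t)\,\delta_0\|_{\ell^2}\le C\epsilon, \tag{23}$$
where $R_h$ is defined by functional calculus.

The spectral measure of $h$ at $\delta_0$ is the law of $2\epsilon\sum_{i\le d}\cos\theta_i$, with independent uniform angles. By Lindeberg's replacement argument, it may be replaced by $\gamma$, with error $O(\epsilon)$, on functions with $|F'''(\xi)|\le C(1+\xi^2)$. By (21), this covers $R_\xi(t)$, $\xi^2R_\xi(t)$ and $R_\xi(t)\overline{R_\xi(s)}$.

On the lattice, $(\eta(0),\tau_t\eta(0))=(h^2G(t))_0$, and $\|h^2\delta_0\|^2\le3$. Thus (14) and (23) imply
$$D_d=\mathcal F[D_d]+O(\epsilon),\qquad\mathcal F[D]=D*R[D]*D+\int\xi^2R_\xi[D]\,\gamma(\xi)\,d\xi.$$
By Section 3.2,
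$$|\mathcal F[D](t)-\mathcal F[D'](t)|\le C\int_0^t\|D-D'\|_s\,ds.$$
Gronwall's lemma shows that $(D_d)$ is Cauchy on every bounded interval. Its limit $D$ is continuous and positive definite, and $\|D_d-D\|_T\le C\epsilon$.

From now on the impurity model, and in particular $\mu_\xi$, refers to this $D$. Equations (22) and (23) at $x=0$ give the self-consistency relation
$$R(t)=\int R_\xi(t)\,\gamma(\xi)\,d\xi. \tag{24}$$

The next statement is proved in the Appendix.

**Proposition 3.4.** *Let $G^\perp$ be the Green function of $H^\perp=\sum_lH_l$, and let $F_d(t,s)=\sum_xG^\perp_x(t)\overline{G_x^\perp(s)}$. On $[0,T]$ one has $\|G-G^\perp\|_{\ell^2}\le C\epsilon$. The derivatives of $F_d$ of order at most three are bounded by $C$, and*
$$\mathcal C_d^{\alpha\beta}(t)=\operatorname{Re}\Big(\frac{i\partial_t-i\partial_s}2\Big)^{\alpha+\beta}F_d(t,s)\Big|_{s=t}+O(\epsilon). \tag{25}$$

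By (23),
$$F_d(t,s)=\int R_\xi(t)\overline{R_\xi(s)}\,\gamma(\xi)\,d\xi+O(\epsilon).$$
The derivatives of order at most two converge as well, by the Arzelà–Ascoli theorem. This proves (i).

### 3.4. Decay at every nonzero interaction

For $\operatorname{Re}z\ge0$, set
$$m(z)=\int_0^\infty e^{-zt-t^2/2}\,dt,\qquad\Delta(z)=\frac1{m(z)}-z.$$
One has $|m|^2\le\pi/2$, $\operatorname{Re}m(-i\xi)=\pi\gamma(\xi)$, and $m(z)=z^{-1}+O(|z|^{-3})$ at infinity. Hence $\operatorname{Re}m>0$, and $\Delta$ is bounded. Moreover $\operatorname{Re}\Delta$ is the Poisson integral of $\pi\gamma/|m|^2\ge2\gamma$, so it is positive on the closed half-plane.

With $z=z(p)=p+\hat K(p)$, equations (24) and (15) become
$$\hat R=m(z),\qquad\hat D=\Delta(z). \tag{26}$$
Both functions are bounded. Consequently $\nu$ has a bounded density $\nu'$, and the spectral measure $\int\mu_\xi\,\gamma(\xi)\,d\xi$ of $a$ has a bounded density $A$.

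Since $\operatorname{Re}z>0$, the function $z$ has finite boundary values at $p=-i\omega$ for almost every $\omega$. Thus $A>0$ and $\nu'>0$ almost everywhere. Let $r(\omega)$ and $v(\omega)$ be the boundary values of $\hat R$ and $\operatorname{Re}\hat K$. By (15),
$$A=|r|^2\big(\nu'+v/\pi\big). \tag{27}$$
The two terms describe elastic and inelastic scattering. We show that the set $Z=\{v=0\}$ is null when $U\neq0$.

*Asymptotic fields.* Write $\tau_t=e^{-it\mathcal E}$ on $L^2$. Since $A$ is bounded, $\int w(s)a(s)\,ds$ converges in $L^2$ for every $w\in L^2(\mathbb R)$. Since $\nu'$ is bounded, $\check u\in L^2(\mathbb R)$ for every $u\in L^2(\nu)$. The operators (12) therefore have limits
$$\eta^\pm_\sigma[u]=\eta_\sigma[u]-i\int_0^{\pm\infty}\check u(s)a_\sigma(s)\,ds. \tag{28}$$
The operators (12) are uniformly bounded. By fact (a) of Section 2.1.1, they and their adjoints converge strongly. Hence each of the families $\eta^+$ and $\eta^-$ satisfies the CAR. Furthermore,
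$$\tau_t\eta^\pm[u]=\eta^\pm[e^{-i\lambda t}u],\qquad\eta^+_\sigma[u]-\eta^-_\sigma[u]=-2\pi i\,(u\nu')(\mathcal E)\,a_\sigma. \tag{29}$$
In particular the ranges of $\eta^\pm$ are closed and reduce $\mathcal E$.

By (28) and Plancherel's theorem, the projections of $a$ on these ranges are $\eta^+[i\bar r]$ and $\eta^-[-ir]$. Each has spectral density $|r|^2\nu'$. By (27), the complementary parts of $a$ have no spectral mass on $Z$. Thus
$$X:=\mathbf 1_Z(\mathcal E)a_\uparrow=\eta_\uparrow^+[i\bar r\mathbf 1_Z]=\eta_\uparrow^-[-ir\mathbf 1_Z]. \tag{30}$$

*Incompatibility with the interaction.* Let $\mathcal S$ be the closed subspace of vectors $Y\in L^2$ such that
$$\{X,Y\}=0,\qquad\{X^*,Y\}=(X,Y)\,1.$$
By (30) and the CAR, $\mathcal S$ contains $\eta_\sigma^\pm[u]$ for both signs and both spins.

Since $\nu'>0$ almost everywhere, the functions $u\nu'$ are dense in $L^2(A\,d\omega)$. By (29), $\mathcal S$ contains the whole cyclic subspace of each $a_\sigma$. In particular it contains $a_\sigma$ and $\mathcal Ea_\sigma=\eta_\sigma(0)+f_\sigma$. By (28) it also contains $\eta_\sigma(0)$. Hence $f_\uparrow\in\mathcal S$.

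On the other hand, $a_\downarrow\in\mathcal S$ and $(X,a_\downarrow)=0$, so $X^*$ commutes with $n_\downarrow$. Therefore
$$\{X^*,f_\uparrow\}=U\,(X,a_\uparrow)\,(n_\downarrow-\rho).$$
The left side is a scalar. If $U\ne0$, this forces $(X,a_\uparrow)=\int_ZA=0$, so $Z$ is null.

The singular part of $\mu_\xi$ is carried by the points at which $\operatorname{Re}\hat R_\xi$ tends to infinity. At such points $z\to-i\xi$, so they belong to $Z$. But
$$\int\mu_\xi(Z)\,\gamma(\xi)\,d\xi=\int_ZA=0.$$
Thus $\mu_\xi$ is absolutely continuous for almost every $\xi$. The Riemann–Lebesgue lemma, applied to (5), completes (ii).

### 3.5. The Green–Kubo integrals

In this subsection $C$ and $c$ are absolute constants. Let $\Pi\le1-\Pi_1$ be the projection on the closed span of the Wick products
$$w(t_1,t_2,t_3)=\big(c_\downarrow(t_3)^*c_\downarrow(t_2)-\langle c_\downarrow(t_3)^*c_\downarrow(t_2)\rangle\big)\,c_\uparrow(t_1).$$
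This span is isometric to $L^2(\chi\,\nu_g^{\otimes3})$, with $w(t_1,t_2,t_3)$ corresponding to $e^{-i(\lambda_1t_1+\lambda_2t_2-\lambda_3t_3)}$.

**Lemma 3.5.** *Let $T\le\infty$, and suppose that $\theta=|U|\,\|g\|_{L^1(0,T)}\le1/8$. There is a complex measure $\Xi$ on $[0,T)^3$, with total variation $\|\Xi-\delta_0\|\le C\theta$, such that for $t<T$*
$$\Pi f(t)=U\int_{[0,t]^3}w(t-s_1,t-s_2,t-s_3)\,\Xi(ds). \tag{31}$$

*Proof.* We use the correlation equations again, now with the fields $c$ as modes. Let $\partial_1,\partial_2,\partial_3$ be the brackets with $c_\uparrow(t'_1)^*$, $c_\downarrow(t'_2)^*$ and $c_\downarrow(t'_3)$. By fact (b) of Section 2.1.1,
$$(w(t'_1,t'_2,t'_3),Y)=\chi\,\langle\partial_1\partial_2\partial_3Y\rangle.$$
Each $\partial_i$ maps one of the four fields $c_\sigma(t),c_\sigma(t)^*$ to a scalar $\phi_i(t)$, and kills the other three.

For $I\subset\{1,2,3\}$, apply $\partial_I$ to (13) and to its adjoint, and iterate the resulting Volterra equations. Each term is an integral over a rooted tree. Its times decrease along the branches, and its leaves carry the functions $\phi_i$, $i\in I$. The rest of the integrand is a product of undifferentiated fields $a,a^*$ and of values of $g$ or $\bar g$ at time differences.

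Bound the fields by one and omit the $\phi_i$. Let $b_j$ be the largest total mass of the terms so obtained when $|I|=j$. Counting the splittings in (7) gives
$$b_1\le1+4\theta b_1,\qquad b_2\le\theta(4b_2+6b_1^2),\qquad b_3\le\theta(4b_3+18b_1b_2+6b_1^3).$$
These inequalities hold for the partial sums. Hence the series converge, with $b_1\le1+8\theta$ and $b_2,b_3\le C\theta$.

In $U^{-1}\partial_1\partial_2\partial_3f(t)$, the term without integrations is $\phi_1(t)\phi_2(t)\phi_3(t)$. The other terms have total mass at most
$$4b_3+18b_1b_2+6(b_1^3-1)\le C\theta.$$
After taking the expectation, each integrand is invariant under time translations, apart from the $\phi_i$. All times in a tree are nonnegative exactly when its three leaf times $t-s_i$ are. Integrating out the other times therefore defines a measure $\Xi(ds)$ that depends neither on $t$ nor on the $t'_i$. ∎

*Integrability of the memory kernel.* Write $\|\cdot\|_1$ for the norm of $L^1(0,T)$, and $g_0(t)=e^{-t^2/2}$. Suppose that $\|K\|_1\le1/10$. Expanding (26) and rearranging (15) gives
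$$R=\sum_{k\ge0}\frac{(-1)^k}{k!}K^{*k}*(t^kg_0),\qquad g=R+R*K*g.$$
It follows that $\|R-g_0\|_1\le2\|K\|_1$, that $\|g\|_1\le2$, and that $\|g-g_0\|_1\le C\|K\|_1$.

For small $U$, Lemma 3.5 applies. Since $f=Uw(0,0,0)$,
$$\Phi(t)=\chi U^2\int_{[0,t]^3}g(t-s_1)\,g(t-s_2)\,\overline{g(t-s_3)}\,\Xi(ds).$$
Using $|g|\le1$, we get $\|\Phi-\chi U^2|g|^2g\|_1\le C\chi|U|^3$. Then (11) gives $\|K\|_1\le C\chi U^2$, which is less than $1/20$ if $U_0$ is small.

By continuity in $T$, all these bounds hold with $T=\infty$. In addition $K$ is bounded, by (11), and
$$\|K-\chi U^2g_0^3\|_{L^1(0,\infty)}\le C\chi|U|^3. \tag{32}$$

*The inelastic rate at all energies.* Estimate (32) does not bound $v$ from below at large $|\omega|$. For this we use (16).

Put $\Lambda=\lambda_1+\lambda_2-\lambda_3$. By (31), $\Pi\hat f(p)$ corresponds to the function
$$\frac U{p+i\Lambda}\int e^{-(p+i\Lambda)\max_is_i}\,e^{i(\lambda_1s_1+\lambda_2s_2-\lambda_3s_3)}\,\Xi(ds).$$
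The integral has modulus at least $1-\|\Xi-\delta_0\|\ge1/2$, uniformly in $p$ and $\lambda$. By (15), also $|\hat g/\hat R|\ge1/2$. Hence
$$\operatorname{Re}\hat K(p)\ge\frac{\chi U^2}{16}\int\frac{\operatorname{Re}p}{|p+i\Lambda|^2}\,d\nu_g^{\otimes3}. \tag{33}$$

Since $\hat g=(p+\Delta(z))^{-1}$, the measure $\nu_g$ has density
$$\frac{\operatorname{Re}\Delta(z)}{\pi|\Delta(z)-i\lambda|^2},\qquad z=z(-i\lambda),\quad|z+i\lambda|\le\frac1{10}.$$
The Poisson representation gives $\operatorname{Re}\Delta(z)\ge\gamma(|\lambda|+1)$, and $\Delta$ is bounded. So this density is at least $ce^{-3\lambda^2/5}$. Letting $p\to-i\omega$ in (33), we obtain
$$v(\omega)\ge c\,\chi U^2e^{-\omega^2/5}\qquad\text{for all }\omega\in\mathbb R. \tag{34}$$
This lower bound decays more slowly than the density of states $\gamma$.

*Conclusion.* The function $\hat R_\xi$ is continuous on the closed half-plane and is $O(1/|p|)$ at infinity. Plancherel's theorem gives
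$$\int_0^\infty|R_\xi|^2\,dt=\frac1{2\pi}\int\frac{d\omega}{|z(-i\omega)+i\xi|^2}. \tag{35}$$
Split the $\xi$ axis at $|\xi-\omega|=1+|\omega|/10$. On the inner part, $(1+\xi^2)\gamma(\xi)\le Ce^{-2\omega^2/5}$, and $\int|z+i\xi|^{-2}d\xi\le\pi/v$. On the outer part, $|z+i\xi|\ge c(1+|\omega|)$. By (34),
$$\int\frac{(1+\xi^2)\gamma(\xi)\,d\xi}{|z(-i\omega)+i\xi|^2}\le\frac{Ce^{-\omega^2/5}}{\chi U^2}+\frac C{1+\omega^2}. \tag{36}$$
Therefore $\int(1+\xi^2)\|R_\xi\|_{L^2}^2\,\gamma(\xi)\,d\xi<\infty$.

By (5), the functions $\mathcal C^{00}$, $\mathcal C^{01}$ and $\mathcal C^{11}$ are the $\gamma$-averages of
$$|R_\xi|^2,\qquad\operatorname{Re}\big(i\dot R_\xi\overline{R_\xi}\big),\qquad\tfrac12|\dot R_\xi|^2-\tfrac12\operatorname{Re}\big(\ddot R_\xi\overline{R_\xi}\big).$$
Equation (19) gives
$$\|\dot R_\xi\|_{L^2}\le(1+|\xi|)\|R_\xi\|_{L^2},\qquad\|\ddot R_\xi\|_{L^2}\le(1+|\xi|)^2\|R_\xi\|_{L^2}+\|K\|_{L^2}.$$
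So all three correlations are absolutely integrable. Integrating by parts, with $\operatorname{Re}\dot R_\xi(0)=0$, we find
$$\begin{aligned}\kappa^{\alpha\beta}&=\operatorname{Re}\int d\xi\,\gamma(\xi)\int_0^\infty\overline{(i\partial_t)^\alpha R_\xi}\,(i\partial_t)^\beta R_\xi\,dt\\&=\pi\iint\omega^{\alpha+\beta}\Big(\frac{d\mu_\xi}{d\omega}\Big)^2\gamma(\xi)\,d\omega\,d\xi.\end{aligned}$$
This is the Gram matrix of the functions $1$ and $\omega$ for a nonzero absolutely continuous measure. It is therefore positive definite.

Finally, let $U\to0$. By (32), $\hat K\to0$ and
$$\frac{v(\omega)}{\chi U^2}\longrightarrow\sqrt{\frac\pi6}\,e^{-\omega^2/6}.$$
By (35), and dominated convergence based on (36),
$$\chi U^2\int\xi^k\|R_\xi\|_{L^2}^2\,\gamma(\xi)\,d\xi\longrightarrow\frac{\sqrt3}{2\pi}\int\omega^ke^{-\omega^2/3}\,d\omega,\qquad k=0,1,2.$$
Since $\|i\dot R_\xi-\xi R_\xi\|_{L^2}\le CU^2\|R_\xi\|_{L^2}$, this gives (6). Theorem 2.2 is proved. ∎

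## 4. Return to the transport problem

### 4.1. Finite dimension

Most rigorous results on clean interacting lattices bound transport from below. Conserved quantities give positive Drude weights, for example in the Hubbard chain away from half filling [ZNP]. Corollary 2.3 shows that this ballistic part disappears in high dimension. Lower bounds on diffusion constants are obtained in [Pr, Do], and conductivity measures for interacting fermions are constructed in [BP].

Finite transport coefficients are known for dynamics with noise [BBO] and for a particle coupled to phonon reservoirs [DK]. Diffusion, or decay of correlations, has also been derived in limits where the coupling vanishes [ESY, LS]. In Theorem 2.2 the coupling stays fixed, and the bath is produced by the interacting system itself.

### 4.2. Infinite dimension

Equation (24) is the self-consistency condition of dynamical mean field theory, and removing a site is its usual formal derivation [GKKR]. Formula (5) is the one predicted by Khurana's argument [Kh]. Its high temperature regime is studied in [Pe] by series expansions and numerics.

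On the mathematical side, [CKP] proves existence of solutions with an approximate impurity solver, and [FPP] derives the large-$d$ mean field dynamics of lattice bosons. A quantum cavity method for random all-to-all models is developed in [SZ]. We know of no earlier proof that the current correlations of the infinite dimensional Hubbard model decay, or that its Green–Kubo integrals are finite.

Several ingredients have precedents besides [PPS].

* Proposition 3.1 is a Lieb–Robinson bound for multi-commutators in the sense of [BP], with the dependence on $d$ made explicit.
* Combining derivative bounds with (3) follows the Glauber calculus of [Du].
* The argument of Section 3.4 is modelled on the Jost–Schroer theorem [StW] and on Åks's principle that scattering implies production [Ak]. Its last step is the spectral averaging of [SiW].
* Tree expansions for locally interacting fermions with integrable propagators go back to [BM].
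* The bound on operator size in the Appendix is of the type used in [Lu].

## Appendix. Decoupling of the layers

We prove Proposition 3.4. We work on a large torus, with constants independent of $L$, and let $L\to\infty$ at the end.

**Growth of the degree.** The commutator with a hopping Hamiltonian acts on a Wick monomial factor by factor. It commutes with $\mathcal N$. On degree $k$, its norm is at most $k$ times that of the hopping matrix. In particular,
$$\Big\|\Big[\sum_lW_l,X\Big]\Big\|_2\le2\|\mathcal NX\|_2.$$
The commutator with the interaction at $x$ acts only on the factor at $x$, whose degree is at most four. It has norm at most $2|U|$. It vanishes if that factor is $1$, and it preserves the set of sites with a nontrivial factor. For $\mathcal L=[H^\perp,\cdot]$ we conclude that
$$\|[\mathcal N,\mathcal L]X\|_2\le16|U|\,\|\mathcal NX\|_2.$$
Hence the evolution under $H^\perp$ satisfies $\|\mathcal NX^\perp(t)\|_2\le e^{16|U|t}\|\mathcal NX\|_2$. Duhamel's formula gives
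$$\|X(t)-X^\perp(t)\|_2\le2\epsilon t\,e^{16|U|t}\|\mathcal NX\|_2. \tag{37}$$
With $X=a_{0\uparrow}$, Bessel's inequality yields $\|G-G^\perp\|_{\ell^2}\le C\epsilon$.

**Time derivatives.** The vector $\mathcal L^ka_{0\uparrow}$ has degree at most $2k+1$ and is supported in $|x|\le k$. A site $x$ has at most $N$ neighbours farther from the origin, and at most $|x|$ neighbours closer to it. By Schur's test, the hopping matrix has norm at most $2\sqrt{k+1}$ on functions supported in $|x|\le k$. Thus $\|\mathcal L^ka_{0\uparrow}\|_2\le C$ for $k\le3$. By Bessel's inequality this bounds the derivatives of $F_d$.

**Factorization.** Put $b_{x\sigma}=[a_{x\sigma},H^\perp]$. The definitions of the currents give
$$\epsilon^{-1}\mathcal J^0=\sum_{x,\sigma}i\,a^*_{x+e_1,\sigma}a_{x\sigma}+\text{h.c.},$$
$$\epsilon^{-1}\mathcal J^1=\Big(\sum_{x,\sigma}\frac i2\big(a^*_{x+e_1,\sigma}b_{x\sigma}+b^*_{x+e_1,\sigma}a_{x\sigma}\big)+\text{h.c.}\Big)+O_{L^2}(\epsilon L^{d/2}).$$
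Under $H^\perp$ the layers are independent, and the particle number of each layer and spin is conserved. A transfer of a particle therefore correlates only with the reverse transfer, between the same layers and with the same spin.

Let $X,X',Y,Y'$ each stand for $a$ or $b$, and let $x,y$ lie in the same layer. By (1),
$$\big\langle(X^*_{x+e_1}Y_x)^*\,(X'^*_{y+e_1}Y'_y)^\perp(t)\big\rangle=\chi\,\big(Y_x,Y'^\perp_y(t)\big)\,\overline{\big(X_x,X'^\perp_y(t)\big)}.$$
Each occurrence of $b$ acts as $i\partial_t$ on the corresponding factor $G^\perp_{x-y}(t)$. Now sum over $x$, $y$, the two spins and the two directions of transfer. This gives (25) for the dynamics of $H^\perp$.

At $t=0$ the same formula shows that $\|\mathcal J^\alpha\|_2\le C\epsilon L^{d/2}$. The currents have degree at most four. By (37), restoring the full dynamics changes the normalized correlations by $O(\epsilon)$. ∎

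## References

[Ak] S. Ø. Åks, J. Math. Phys. 6 (1965), 516.

[BBO] G. Basile, C. Bernardin, S. Olla, *Thermal conductivity for a momentum conservative model*, Comm. Math. Phys. 287 (2009).

[BLR] F. Bonetto, J. L. Lebowitz, L. Rey-Bellet, *Fourier's law: a challenge to theorists*, in Mathematical Physics 2000, Imperial College Press.

[BM] D. D. Botvich, V. A. Malyshev, Comm. Math. Phys. 91 (1983), 301.

[BP] J.-B. Bru, W. de Siqueira Pedra, *Lieb–Robinson Bounds for Multi-Commutators and Applications to Response Theory*, Springer, 2017.

[CKP] É. Cancès, A. Kirsch, S. Perrin-Roussel, *A mathematical analysis of IPT-DMFT*, arXiv:2406.03384.

[DK] W. De Roeck, A. Kupiainen, *Diffusion for a quantum particle coupled to phonons in $d\ge3$*, Comm. Math. Phys. 323 (2013).

[Do] B. Doyon, *Diffusion and superdiffusion from hydrodynamic projections*, J. Stat. Phys. 186 (2022).

[Du] M. Duerinckx, *On the size of chaos via Glauber calculus in the classical mean-field dynamics*, Comm. Math. Phys. 382 (2021).

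[ESY] L. Erdős, M. Salmhofer, H.-T. Yau, *Quantum diffusion of the random Schrödinger evolution in the scaling limit*, Acta Math. 200 (2008).

[FPP] S. Farhat, D. Périce, S. Petrat, *Mean-field dynamics of the Bose–Hubbard model in high dimension*, arXiv:2501.05304.

[GKKR] A. Georges, G. Kotliar, W. Krauth, M. J. Rozenberg, Rev. Mod. Phys. 68 (1996), 13.

[Kh] A. Khurana, *Electrical conductivity in the infinite-dimensional Hubbard model*, Phys. Rev. Lett. 64 (1990), 1990.

[LS] J. Lukkarinen, H. Spohn, *Weakly nonlinear Schrödinger equation with random initial data*, Invent. Math. 183 (2011).

[Lu] A. Lucas, *Non-perturbative dynamics of the operator size distribution in the Sachdev–Ye–Kitaev model*, J. Math. Phys. 61 (2020).

[MV] W. Metzner, D. Vollhardt, *Correlated lattice fermions in $d=\infty$ dimensions*, Phys. Rev. Lett. 62 (1989), 324.

[Pe] E. Perepelitsky et al., Phys. Rev. B 94 (2016), 235115.

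[PPS] T. Paul, M. Pulvirenti, S. Simonella, *On the size of chaos in the mean field dynamics*, Arch. Ration. Mech. Anal. 231 (2019).

[Pr] T. Prosen, Phys. Rev. E 89 (2014), 012142.

[SiW] B. Simon, T. Wolff, Comm. Pure Appl. Math. 39 (1986), 75.

[StW] R. F. Streater, A. S. Wightman, *PCT, Spin and Statistics, and All That*, Benjamin, 1964.

[SZ] A. Schmidhuber, A. Zlokapa, *Polynomial-time classical algorithms for mean-field models up to the glass transition*, arXiv:2610.06807.

[ZNP] X. Zotos, F. Naef, P. Prelovšek, *Transport and conservation laws*, Phys. Rev. B 55 (1997), 11029.
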